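\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\F}{\mathbb F}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Span}{span}

\begin{document}
\title{High-degree uniformity of the M\"obius function over $\Fq[t]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be a power of an odd prime $p$. We study the averages
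\[
\frac1{q^n}\sum_{\deg f<n}\mu(f)\,e^{2\pi iP(f)/p},
\]
where $P$ is a polynomial of degree at most $k$ over $\Fp$ in the coordinates of $f\in\Fq[t]$. We prove that they are $O_q(q^{-cn/k^2})$, uniformly in $k$, where $c>0$ depends only on $p$. This gives cancellation for all $k=o(\sqrt n)$, whereas earlier results concern a fixed degree $k<p$. The factor $k^2$ cannot be replaced by $k^{1-\delta}$ for any $\delta>0$. As a consequence, $\mu$ does not correlate with small bounded-depth circuits with gates counting modulo $p$. The proof rests on a new estimate for quadratic character sums twisted by phases of high degree, and on the distribution of the factorisations of the Wronskians $bf'-b'f$.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $p$ is an odd prime and $q=p^s$. For $f\in\Fq[t]$, the M\"obius function $\mu(f)$ equals $(-1)^j$ if $f$ is a unit times a product of $j$ distinct monic irreducibles, and $0$ otherwise. Write $G_n$ for the space of polynomials of degree less than $n$, and $A_n=t^n+G_n$ for the set of monic polynomials of degree $n$. Both are affine spaces of dimension $sn$ over $\Fp$. An $\Fp$-valued function on such a space has \emph{degree at most $k$} if it is a polynomial of degree at most $k$ in some, hence any, system of affine coordinates over $\Fp$. With $e_p(x)=\exp(2\pi ix/p)$, we are interested in the sums
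\begin{equation}\label{eq:sum}
\sum_{f\in G_n}\mu(f)e_p(P(f)),\qquad \deg P\le k.
\end{equation}
The phases in \eqref{eq:sum} include all additive characters of $\Fq$ evaluated at polynomials of degree at most $k$ over $\Fq$ in the coefficients of $f$.

These sums are function field counterparts of the correlations with nilsequences estimated by Green and Tao \cite{GT}. For $k=1$, Bienvenu and L\^e \cite{BL} and Porritt \cite{Por} bounded \eqref{eq:sum} by $q^{(3/4+o(1))n}$. For quadratic polynomials over $\Fq$, Bienvenu and L\^e obtained the bound $O_q(q^{n-n^c})$. Meilin \cite{Mei} proved a bound of similar shape in higher degree, under a condition on the characteristic. Mili\'cevi\'c and Ran\dj elovi\'c \cite{MR} then obtained a power saving $O_k(p^{(1-\eps_k)n})$ for $k<p$; they work over $\Fp$ and remark that their proof extends to other finite fields.

In this line of work one starts from Vaughan's identity and linearises the phase by applying the Cauchy--Schwarz inequality about $k$ times or more. Each application halves the exponent saved. So even if the condition $k<p$ were lifted, this approach would stop at $k\asymp\log n$. Our main result has no condition relating $k$ to $p$, and its exponent is polynomial in $1/k$.

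\begin{theorem}\label{thm:main}
There is a constant $c=c(p)>0$ such that for all $n,k\ge1$ and every $P:A_n\to\Fp$ of degree at most $k$,
\begin{equation}\label{eq:main}
\frac1{q^n}\sum_{f\in A_n}\mu(f)e_p(P(f))\ll_q q^{-cn/k^2}.
\end{equation}
The same holds with $G_n$ in place of $A_n$.
\end{theorem}

Thus there is cancellation whenever $k=o(\sqrt n)$. A bound of the shape obtained in \cite{BL} for $k=2$ holds for all $k\le n^{1/2-\delta}$, for any fixed $\delta>0$. Some polynomial dependence on $k$ is unavoidable.

\begin{proposition}\label{prop:lower}
Let $j\ge2$ divide $n$. There is a function $P:A_n\to\Fp$ of degree at most $(p-1)sj$ for which the left-hand side of \eqref{eq:main} has modulus at least $(2n)^{-n/j}$.
\end{proposition}

Taking $n=j^2$, we see that $k^2$ cannot be replaced by $k^{1-\delta}$ in \eqref{eq:main}. We do not know whether there is cancellation for all $k=o(n)$. We also leave open the case $p=2$, where the quadratic character on which our proof is built is not available. Finally, our constant $c$ depends on $p$, while the exponent in \cite{MR} does not.

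We record three consequences. The first extends the estimate for $e(\alpha f^2+\beta f)$ in \cite[Theorem 3]{BL} to Weyl sums of any degree up to $\exp(o(\sqrt n))$. The character $e(\cdot)$ is defined in Section \ref{sec:notation}.

\begin{corollary}\label{cor:weyl}
There is $c=c(p)>0$ such that for every polynomial $F$ of degree $j\ge2$ with coefficients in $\Fq((1/t))$,
\[
\sum_{f\in G_n}\mu(f)e(F(f))\ll_q q^{n-cn/(\log j)^2}.
\]
\end{corollary}

In the integers, Green \cite{Gre} proved that $\mu$ is orthogonal to bounded-depth circuits of polynomial size in the binary digits. This is conjectured to remain true when $\mathrm{MOD}_p$ gates are allowed, and also for polynomials over $\Fp$ of polylogarithmic degree; see Kalai, Kumar and Volk \cite{KKV}. Theorem \ref{thm:main} and the next corollary prove the analogues of these two conjectures over $\Fq[t]$, when $p$ is the characteristic and is odd. Our circuits have NOT gates, and AND, OR and $\mathrm{MOD}_p$ gates of unbounded fan-in. Their inputs are the truth values of the statements ``the coefficient of $t^i$ in $f$ is $a$''.

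\begin{corollary}\label{cor:circuits}
If $F:A_n\to\{0,1\}$ is computed by a circuit of depth $h$ with at most $S$ gates, where $S\ge2$, then for some $c=c(q,h)>0$,
\[
\frac1{q^n}\sum_{f\in A_n}\mu(f)F(f)\ll_q\exp\bigl(-cn^{1/3}(\log S)^{-2h/3}\bigr).
\]
\end{corollary}

The last consequence says that phases of degree $k$ cannot tell the von Mangoldt function $\Lambda$ from a truncation involving only divisors of degree $O(k^2\log n)$.

\begin{corollary}\label{cor:primes}
Let $\Lambda_z(f)=-\sum_{E\mid f,\ \deg E\le z}\mu(E)\deg E$, the sum being over monic $E$. With $P$ and $c$ as in Theorem \ref{thm:main} and $1\le z\le n$,
\[
\sum_{f\in A_n}\bigl(\Lambda(f)-\Lambda_z(f)\bigr)e_p(P(f))\ll_q n^2q^{n-cz/k^2}.
\]
\end{corollary}

The proof of Theorem \ref{thm:main} uses neither Vaughan's identity nor a structure theory for $P$. The cancellation comes from the following estimate for complete sums.

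\begin{theorem}\label{thm:char}
For each $\gamma\ge1$ there is $c=c(p,\gamma)>0$ with the following property. Let $\F$ be a field with $p^\ell$ elements and $\chi$ its quadratic character. Let $g\in\F[x]$ have degree $\gamma$ and a simple root in $\F$. Then for all $k\ge1$ and every $P:\F\to\Fp$ of degree at most $k$ over $\Fp$,
\[
\sum_{x\in\F}\chi(g(x))e_p(P(x))\ll_{p,\gamma}p^{\ell-c\ell/k^2}.
\]
\end{theorem}

Weil's bound does not apply here, since the degree of $P$ as a polynomial in $x$ may be comparable to $p^\ell$. We count dimensions instead, following Smolensky \cite{Smo}. Kopparty \cite{Kop} used Smolensky's method to show that the cubic residue character of $\F_{2^\ell}$ has correlation $o(1)$ with polynomials of degree up to a small power of $\ell$. Bounds of the shape $\exp(-cn/k^2)$ were first proved by Chattopadhyay, Hatami, Lee, Lovett, Tal and Viola \cite{CHLLTV}, for parity and for the XOR of majorities on disjoint blocks of variables. From them we take the idea of using blocks of length about $k^2$ and weighting a product basis so that $P$ becomes a term of lower order. The difficulty in Theorem \ref{thm:char} is that $\chi(g(x))$ comes with no decomposition into functions of disjoint blocks.

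To pass from $\mu$ to $\chi$, we use the fact that $\mu$ restricts to a shifted Jacobi symbol on each coset $f+b\,\Fq[t^p]$. This phenomenon was found by Conrad, Conrad and Gross \cite{CCG} and exploited by Sawin and Shusterman \cite{SS}. The modulus is the Wronskian $bf'-b'f$, whose degree is about $p$ times the dimension of the available part of the coset. When the Wronskian has no large prime factor, van der Corput's method in the form used by Graham and Ringrose \cite{GR} leads to a complete sum after $p$ steps, a number which does not depend on $k$. For a given $b$ most cosets are not of this kind. We show that, as $b$ varies, those which are cover the squarefree polynomials almost uniformly.

Section \ref{sec:prelim} contains notation and auxiliary facts. Theorem \ref{thm:char} is proved in Section \ref{sec:char}. In Section \ref{sec:cosets} we estimate the sum over a single coset and deduce Theorem \ref{thm:main} from the covering statement, which is proved in Section \ref{sec:exp}. The corollaries and Proposition \ref{prop:lower} are derived in Section \ref{sec:conseq}.

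\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and basic facts}\label{sec:notation}
We write $\E_{x\in X}$ for the average over a finite set $X$. The letter $\varpi$ denotes a monic irreducible polynomial, and $\cI_j$ is the set of those of degree $j$. Recall that $|\cI_j|\ge q^j/(2j)$. Moduli and divisors are always monic, $\phi$ is Euler's function and $\tau$ is the divisor function.

The norm $|f|=q^{\deg f}$ extends to $\Fq((1/t))$, and $\|\alpha\|$ denotes the distance from $\alpha$ to $\Fq[t]$. Let $(\alpha)_{-1}$ be the coefficient of $t^{-1}$ in $\alpha$, and put $e(\alpha)=e_p(\Tr_{\Fq/\Fp}(\alpha)_{-1})$. We have $(\alpha f)_{-1}=0$ for all $f\in G_d$ if and only if $\|\alpha\|<q^{-d}$.

We put $\cO=\Fq[t^p]$. This ring is both the set of $p$th powers in $\Fq[t]$ and the kernel of differentiation. If $E$ is squarefree, then $E$ divides $f$ and $f'$ exactly when $E^2\mid f$. Comparing cardinalities, we see that
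\begin{equation}\label{eq:jet}
f\mapsto(f,f')\ \text{ induces a bijection }\ \Fq[t]/(E^2)\to\bigl(\Fq[t]/(E)\bigr)^2.
\end{equation}

For monic $f$, let $\Res(f,g)$ be the product of the values of $g$ at the roots of $f$, counted with multiplicity. If $\chi$ is the quadratic character of $\Fq$, Pellet's formula (see \cite{CCG}) states that
\begin{equation}\label{eq:pellet}
\mu(f)=(-1)^n\chi\bigl((-1)^{n(n-1)/2}\Res(f,f')\bigr)\qquad(f\in A_n).
\end{equation}

\subsection{Hayes characters}\label{sec:hayes}
We use the notation of \cite[Section 2.2]{BL}. Two monic polynomials are congruent modulo $R_{l,Q}$ if they are congruent modulo $Q$ and share the $l$ coefficients that follow the leading one. The classes coprime to $Q$ form a group $G_{l,Q}$ of order $q^l\phi(Q)$. By Hayes \cite{Hay} and Rhin \cite{Rhi}, the $L$-function of a nonprincipal character $\lambda$ of $G_{l,Q}$ is a polynomial of degree less than $l+\deg Q$ whose inverse roots have modulus at most $q^{1/2}$. Hence $|\sum_{f\in A_j}\Lambda(f)\lambda(f)|\le(l+\deg Q)q^{j/2}$, and so
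\begin{equation}\label{eq:RH}
\E_{\varpi\in\cI_j}\lambda(\varpi)\ll(l+\deg Q+1)q^{-j/2}.
\end{equation}

Suppose that $m\ge l+\deg Q$, so that every class meets $A_m$ in the same positive number of elements. A function $F$ on $A_m$ is \emph{$R_{l,Q}$-periodic} if it is constant on classes. It then induces a function on $G_{l,Q}$, and we let $\|F\|_{l,Q}$ be the sum of the moduli of the coefficients in the expansion of that function in characters. Multiplying two such expansions gives
\begin{equation}\label{eq:submult}
\|F_1F_2\|_{\max(l_1,l_2),Q_1Q_2}\le\|F_1\|_{l_1,Q_1}\|F_2\|_{l_2,Q_2}
\end{equation}
whenever both sides are defined.

\subsection{Divisor bounds and Ramanujan sums}
For $0\le \deg E\le2n$ we have $|E|/\phi(E)\le\tau(E)\le q^{o(n)}$; see \cite[Section 2.4]{BL} for the second inequality. Let $c_E(W)$ be the sum of $e(aW/E)$ over the invertible residues $a$ modulo $E$. It is multiplicative in $E$, and $c_\varpi(W)=|\varpi|1_{\varpi\mid W}-1$. Therefore
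\begin{equation}\label{eq:raman}
\sum_{E\mid Q}\frac{\mu(E)}{\phi(E)}c_E(W)=\frac{|Q|}{\phi(Q)}1_{(W,Q)=1}.
\end{equation}
Following Heath-Brown \cite{HB}, we shall model products of large primes by
\[
\nu_z(W)=\sum_{\deg E\le z}\frac{\mu(E)}{\phi(E)}c_E(W).
\]
For squarefree $E$ we have $|c_E(W)|=\phi((E,W))$. So if $W\ne0$ and $z,\deg W\le2n$,
\begin{equation}\label{eq:nuz}
|\nu_z(W)|\le\tau(W)\sum_{\deg E\le z}\frac1{\phi(E)}\le q^{o(n)}.
\end{equation}

\subsection{Jordan blocks}
Let $K$ be an algebraic closure of $\Fp$, and put
\[
\sigma=\sin^2(\pi/2p)\le1/4.
\]
The next lemma comes from the classical rule for tensoring Jordan blocks in characteristic $p$.

\begin{lemma}\label{lem:jordan}
For $1\le j\le m$, let $T_j$ be an endomorphism of a finite-dimensional $K$-vector space $B_j$, with $T_j^2=0$ and $\rk T_j\ge\frac38\dim B_j$. Let $T_j$ act on the $j$th factor of $\cB=B_1\otimes\dots\otimes B_m$, and put $T=T_1+\dots+T_m$. Then
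\[
\dim\cB-p\rk T^{p-1}\le p\,(1-3\sigma/2)^m\dim\cB.
\]
\end{lemma}

\begin{proof}
Consider vector spaces equipped with an endomorphism whose $p$th power is zero. On a tensor product we take the sum of the two endomorphisms. Let $J_i$ be the Jordan block of size $i$, with $J_0=0$. Then $J_2\otimes J_i$ is $K[a,b]/(a^2,b^i)$ with multiplication by $a+b$. This map has a cokernel of dimension $\min(2,i)$, which is the number of its blocks. Moreover $(a+b)^i=iab^{i-1}$ and $(a+b)^{i+1}=0$. Hence
\[
J_2\otimes J_i\cong J_{i-1}\oplus J_{i+1}\quad(1\le i<p),\qquad J_2\otimes J_p\cong J_p\oplus J_p.
\]
Put $\delta(J_i)=\sin(\pi i/p)/\sin(\pi/p)$ and extend $\delta$ additively to direct sums. Then tensoring with $J_2$ multiplies $\delta$ by $2\cos(\pi/p)=2-4\sigma$. The space $B_j$ is a sum of $\rk T_j$ copies of $J_2$ and some copies of $J_1$, so
\[
\delta(\cB)=\prod_j(\dim B_j-4\sigma\rk T_j)\le(1-3\sigma/2)^m\dim\cB.
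\]
Finally, $\dim\cB-p\rk T^{p-1}$ is the total size of the blocks of size less than $p$. Each of these contributes at least $1$ to $\delta(\cB)$, and $\delta(J_p)=0$.
\end{proof}

\subsection{A lacunary sum}
Given $r\ge1$, define for real $a$
\[
\psi(a)=\sum_{i=1}^r\cos(2\pi a/p^i).
\]

\begin{lemma}\label{lem:psi}
The function $\psi$ has period $p^r$ and the following properties.
\begin{enumerate}
\item[(i)] $\psi(a+p^r/2)=-\psi(a)$.
\item[(ii)] $|\psi(a)-\psi(a')|\le\pi|a-a'|$, and $|\psi(a+p^i)-\psi(a)|\le\pi$ for all integers $i\ge0$.
\item[(iii)] If $r$ is large in terms of $p$, then $\psi(a)\le-\sqrt r/10$ for at least $\frac25p^r$ integers $0\le a<p^r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because $p$ is odd, and (ii) because $\sum_{j\ge1}2\pi p^{-j}\le\pi$. Let $\theta$ be uniform in $[0,1)$. By (ii), $\psi(\lfloor p^r\theta\rfloor)$ is within $\pi$ of $\sum_{i=0}^{r-1}\cos(2\pi p^i\theta)$. By the central limit theorem for lacunary series \cite{SZ}, this sum divided by $\sqrt{r/2}$ tends in distribution to a standard Gaussian. The probability that a standard Gaussian is at most $-\sqrt2/10$ exceeds $0.44$, which gives (iii).
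\end{proof}

\section{Character sum estimates}\label{sec:char}

Here we prove Theorem \ref{thm:char}. The notation introduced in this section is local to it. If $U$ and $V$ are subspaces of a $K$-algebra, $UV$ is the span of the products of their elements.

Every $\Fp$-linear form on $\F$ has the shape $\Tr_{\F/\Fp}(ax)$. Thus $P$ is a $K$-linear combination of products of at most $k$ of the functions $x^{p^i}$, $0\le i<\ell$. Multiplication by $P$ therefore changes the base $p$ digits of the exponent of a typical monomial only slightly, while multiplication by $\chi(g)=g^{(p^\ell-1)/2}$ affects all of them. We cut the digits into blocks and adjoin square roots in order to factor $\chi(g)$ into signs, two for each block. Neighbouring blocks interact through carries, and we construct a filtration of each block which absorbs these carries.

Put $D=8k$ and $r=r_1k^2$. We choose the integer $r_1=r_1(p,\gamma)$ so large that, for every $k\ge1$, Lemma \ref{lem:psi}(iii) applies and
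\begin{equation}\label{eq:r}
\pi D\le\sqrt r/10,\qquad(2r+2\gamma+2)^D\le p^r/32.
\end{equation}
This is possible because the first inequality gives $D\le\sqrt r$.

\subsection{A single block}
Let $L\ge3r$, and let $g\in K[u]$ have degree $\gamma$ and a simple zero at $0$. The ring
\[
\cR=K[u,g^{-1}][y,z]\big/\bigl(y^2-g,\ z^2-g^{p^{2r}}\bigr)
\]
is free over $K[u,g^{-1}]$ with basis $1,y,z,yz$. Let $Y$ be the $K$-span of this basis, and put
\begin{gather*}
B=\{h\in K[u]:\deg h<p^L\}\,Y,\\
C=\{h(u)/g:\deg h\le2\gamma\},\qquad C^+=\{h(u^{p^L})/g^{p^L}:\deg h\le2\gamma\}.
\end{gather*}
One should think of $C$ and $C^+$ as the incoming and outgoing carries. Note that $1,g,1/g\in C$, and that $u^{ip^L}\in C^+$ for $0\le i\le\gamma$. We also define the units
\[
\eps=y^{p^{2r}}/z,\qquad\zeta=z^{p^{L-2r}}.
\]

\begin{lemma}\label{lem:block}
There are subspaces $F^0\subset F^1\subset\cdots$ of $B$, with $F^w=B$ for $w\ge D$, such that
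\begin{enumerate}
\item[(a)] $CF^w\subset F^{w+1}$ for $w<D$, and $CB\subset BC^+$;
\item[(b)] $hF^w\subset F^{w+2}C^+$ for all $w$ and all $h\in\{y,\zeta,u,u^p,\dots,u^{p^{L-1}}\}$;
\item[(c)] $\eps B\subset BC^+$, $\ \eps F^1\subset B$, and $\eps F^0\cap F^{D-1}=0$;
\item[(d)] $\dim F^0\ge\frac38\dim B$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with the assertions about $B$. If $h\in K[u]$ has degree less than $(2\gamma+1)p^L$, then expanding $h$ in powers of $u^{p^L}$ shows that $hg^{-p^L}Y\subset BC^+$. If $\deg b<p^L$, the elements
\[
cb\quad(c\in C),\qquad u^{p^i}b\quad(i<L),\qquad g^jb\quad(|j|\le p^L)
\]
all have the form $hg^{-p^L}$ with such an $h$. Each of $y,\zeta,\eps$ permutes $1,y,z,yz$ up to factors $g^j$ with $|j|\le p^L$. Hence multiplication by $y$, $\zeta$, $\eps$, $u^{p^i}$ or an element of $C$ maps $B$ into $BC^+$. For later use we note that, for $\alpha,\beta\in\{0,1\}$,
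\begin{equation}\label{eq:eps}
\eps\,y^\alpha z^\beta=g^j\,y^{1-\alpha}z^{1-\beta},\qquad j=\alpha+\beta p^{2r}-\frac{p^{2r}+1}2.
\end{equation}

Put $u_1=u^{p^r}$ and $u_2=u^{p^{2r}}$. Let $X_0,X_1,X_2$ be the spaces of polynomials in $u,u_1,u_2$ of degrees less than $p^r,p^r,p^{L-2r}$ respectively. Multiplication identifies $X_0\otimes X_1\otimes X_2\otimes Y$ with $B$. We choose subspaces in each of the first three factors.

\emph{Low digits.} Let $U^D=X_0$. For $w=D-1,\dots,0$, let $U^w$ consist of those $b\in U^{w+1}$ for which
\begin{equation}\label{eq:U}
Cb\subset U^{w+1}\qquad\text{and}\qquad u^{p^i}b\in U^{w+1}+u_1U^{w+1}\quad(0\le i<r).
\end{equation}
Let $n_w$ be the codimension of $U^w$ in $X_0$. We have $Cb\subset X_0$ if $g\mid b$ and $\deg b<p^r-\gamma$, which amounts to $2\gamma$ linear conditions. Also $u^{p^i}b\in X_0+u_1X_0$ for all $b\in X_0$ and $i<r$. Therefore
\[
n_w\le n_{w+1}+2\gamma+(2\gamma+1)n_{w+1}+2rn_{w+1}.
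\]
It follows that $n_w+1\le(2r+2\gamma+2)(n_{w+1}+1)$, so $n_0\le p^r/32$ by \eqref{eq:r}.

\emph{Middle digits.} Let
\[
V^w=\Span\{u_1^a:0\le a<p^r,\ \psi(a)\le\pi(w-D)\}.
\]
By Lemma \ref{lem:psi} and \eqref{eq:r}, we have $\dim V^0\ge\frac25p^r$ and
\begin{equation}\label{eq:V}
u_1^{p^i}V^w\subset V^{w+1}+u_2V^{w+1}\qquad(0\le i<r).
\end{equation}

\emph{High digits.} The element $z^2=g^{p^{2r}}$ is a polynomial of degree $\gamma$ in $u_2$. Let $H\subset X_2$ consist of its multiples of degree less than $p^{L-2r}-\gamma$ in $u_2$. The codimension of $H$ is $2\gamma\le\frac1{32}\dim X_2$.

Now define
\[
F^w=U^wV^wHY\quad(w=0,1),\qquad F^w=U^wV^wX_2Y\quad(2\le w<D).
\]
Then (d) holds because $\frac25(\frac{31}{32})^2\ge\frac38$, and (a) follows from \eqref{eq:U}.

In (b) we may assume that $w+2<D$. The case $h=y$ follows from (a), since $yY\subset Y+gY$. Next, every polynomial in $u_2$ of degree less than $(\gamma+1)p^{L-2r}$ lies in $X_2C^+$. Hence $hX_2Y\subset X_2YC^+$ for $h=\zeta$ and for $h=u^{p^i}$ with $2r\le i<L$, which settles these cases. If $h=u^{p^i}$ with $i<2r$, then \eqref{eq:U} and \eqref{eq:V} give
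\[
hU^wV^w\subset U^{w+1}V^{w+1}+u_2U^{w+1}V^{w+1},
\]
and we conclude by using $u_2X_2\subset X_2C^+$.

It remains to prove the last two parts of (c). An element of $X_0X_1H$ is divisible by $g^{p^{2r}}$ and has degree less than $p^L-\gamma p^{2r}$ in $u$. Since $|j|\le p^{2r}$ in \eqref{eq:eps}, we get $\eps F^1\subset B$.

Suppose that $b=\sum b_{\alpha\beta}(u)y^\alpha z^\beta$ is a nonzero element of $F^0$ with $\eps b\in F^{D-1}$. Choose a nonzero coefficient $b_{\alpha\beta}$, and let $v$ be its order of vanishing at $0$. Since $g$ has a simple zero there, the corresponding coefficient $g^jb_{\alpha\beta}$ of $\eps b$ has order $v+j$. Every monomial $u^i$ occurring in an element of $F^{D-1}$ satisfies $\psi(\lfloor i/p^r\rfloor)\le-\pi$. Thus $\psi(a)\le-\pi$ and $\psi(a')\le-\pi$, where $a=\lfloor v/p^r\rfloor$ and $a'=\lfloor(v+j)/p^r\rfloor$. On the other hand $j\equiv(p^{2r}\pm1)/2\pmod{p^{2r}}$ by \eqref{eq:eps}. Hence $a'\equiv a+p^r/2+\theta\pmod{p^r}$ for a real number $\theta$ with $|\theta|<2$. Lemma \ref{lem:psi} gives $\psi(a')>-\psi(a)-2\pi\ge-\pi$, a contradiction.
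\end{proof}

\subsection{Joining the blocks}
Let $g$ and $P$ be as in Theorem \ref{thm:char}. After a translation, the simple root of $g$ is $0$. Let $m=\lfloor\ell/3r\rfloor$. We shall prove that
\begin{equation}\label{eq:goal}
\Bigl|\sum_{x\in\F}\chi(g(x))e_p(P(x))\Bigr|\le p(1+\gamma)\,p^\ell(1-\sigma/2)^m,
\end{equation}
which implies the theorem. We may assume that $m\ge1$. Write $\ell=L_1+\dots+L_m$ with all $L_j\ge3r$, and put $\ell_j=L_1+\dots+L_{j-1}$. Blocks are indexed modulo $m$.

Let $\Omega$ be the set of $(x,y_1,z_1,\dots,y_m,z_m)\in\F\times K^{2m}$ such that
\[
g(x)\ne0,\qquad y_j^2=g(x)^{p^{\ell_j}},\qquad z_j^2=g(x)^{p^{\ell_j+2r}}\qquad(1\le j\le m).
\]
It has $4^m$ points above each $x$ with $g(x)\neq0$. Let $\cA$ be the algebra of functions $\Omega\to K$.

Let $g_j$ be obtained by raising the coefficients of $g$ to the power $p^{\ell_j}$. We apply Lemma \ref{lem:block} to $g_j$ and $L_j$, and give the resulting objects the subscript $j$. There is a homomorphism $\cR_j\to\cA$ sending $u,y,z$ to $x^{p^{\ell_j}},y_j,z_j$; when computing in $\cA$ we omit it from the notation. The images of $C_j^+$ and $C_{j+1}$ coincide. This is true for $j=m$ as well, because $x^{p^\ell}=x$.

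The functions $\eps_j$ and $\eta_j=\zeta_j/y_{j+1}$ have square $1$, and
\[
\eps_j\eta_j=\frac{y_j}{y_{j+1}}\,g(x)^{p^{\ell_j}(p^{L_j}-1)/2}.
\]
The product over $j$ telescopes to give
\begin{equation}\label{eq:factor}
\prod_{j=1}^m\eps_j\eta_j=g(x)^{(p^\ell-1)/2}=\chi(g(x)).
\end{equation}

\begin{proposition}\label{prop:equi}
Let $a_j\in\Fp^\times$ and $a'_j\in\Fp$ for $1\le j\le m$, and define $\Phi:\Omega\to\Fp$ by $\Phi=P(x)+\sum_j(a_j\eps_j+a'_j\eta_j)$. Then
\[
\Bigl|\sum_{\omega\in\Omega}e_p(\Phi(\omega))\Bigr|\le p(1+\gamma)\,4^mp^\ell(1-3\sigma/2)^m.
\]
\end{proposition}

\begin{proof}
Let $\cB=B_1\otimes\dots\otimes B_m$, of dimension $4^mp^\ell$, and let $\iota:\cB\to\cA$ be given by multiplication. The image of $\iota$ contains all $x^a\prod_jy_j^{\alpha_j}z_j^{\beta_j}$ with $0\le a<p^\ell$ and $\alpha_j,\beta_j\in\{0,1\}$. So $\iota$ is surjective, and $\dim\ker\iota\le\gamma4^m$.

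Choose a basis of $B_j$ adapted to the filtration $F_j^w$. The \emph{weight} of a basis vector is the least $w$ for which it lies in $F_j^w$. By Lemma \ref{lem:block}(c), we can arrange that $\eps_jb$ is a basis vector of weight $D$ whenever $b$ is a basis vector of weight $0$. Define $T_j$ on $B_j$ by $T_jb=a_j\eps_jb$ if $b$ has weight $0$, and $T_jb=0$ for the other basis vectors. Then $T_j^2=0$ and $\rk T_j\ge\frac38\dim B_j$. We grade $\cB$ by adding the weights of the factors, so that $T=\sum T_j$ is homogeneous of degree $D$. Let $\cB^w$ be the span of the basis vectors of weight at most $w$, and let $\cA^w=\iota(\cB^w)$.

We first show that
\begin{equation}\label{eq:carry}
C_j\cA^w\subset\cA^{w+1}.
\end{equation}
Consider a basis vector $b_1\otimes\dots\otimes b_m$ of weight at most $w$. If every $b_i$ has weight $D$, then $\cA^w=\cA$ and there is nothing to prove. Otherwise let $i$ be the first of the indices $j,j+1,\dots$ for which $b_i$ has weight less than $D$. By Lemma \ref{lem:block}(a), we have in $\cA$
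\[
C_jB_j\cdots B_{i-1}\subset B_j\cdots B_{i-1}C_i.
\]
The weights in the blocks $j,\dots,i-1$ were maximal, so they do not increase. By (a) again, $C_i$ is absorbed by the $i$th block, whose weight increases by at most $1$. This proves \eqref{eq:carry}.

By Lemma \ref{lem:block}(b) and \eqref{eq:carry}, multiplication by $y_j$, $\zeta_j$ or $x^{p^i}$ maps $\cA^w$ into $\cA^{w+3}$. Since $\eta_j=\zeta_j\cdot y_{j+1}\cdot y_{j+1}^{-2}$ and $y_{j+1}^{-2}\in C_{j+1}$, it follows that
\[
P\cA^w\subset\cA^{w+3k},\qquad\eta_j\cA^w\subset\cA^{w+7}.
\]
Both $3k$ and $7$ are less than $D$. Next, for a basis vector $b=b_1\otimes\dots\otimes b_m$ of weight $w$, we claim that
\[
a_j\eps_j\,\iota(b)-\iota(T_jb)\in\cA^{w+D-1}.
\]
If $b_j$ has weight $0$, the difference vanishes. If it has weight $1$, then $\eps_jb_j\in B_j$, so the weight increases by at most $D-1$. If it has weight at least $2$, then $\eps_jb_j\in B_jC_j^+$. The weight of the $j$th block then increases by at most $D-2$, and the carry adds at most $1$ by \eqref{eq:carry}.

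We conclude that there is an endomorphism $T'$ of $\cB$ such that
\[
\Phi\,\iota(b)=\iota\bigl((T+T')b\bigr)\quad\text{for all }b\in\cB,\qquad T'\cB^w\subset\cB^{w+D-1}\quad\text{for all }w.
\]
For $v\in\Fp$ put $E_v=1-(T+T'-v)^{p-1}$. Then $\iota(E_vb)=1_{\Phi=v}\,\iota(b)$, so
\[
\#\{\Phi=v\}=\rk(\iota E_v)\ge\rk E_v-\gamma4^m.
\]
If the component of $b$ of highest weight is $b^*$, of weight $w$, then the component of $E_vb$ of weight $w+(p-1)D$ is $-T^{p-1}b^*$. Hence $E_v$ is injective on any graded complement of $\ker T^{p-1}$. So each value of $\Phi$ is taken at least $\rk T^{p-1}-\gamma4^m$ times. As $\sum_ve_p(v)=0$, we obtain
\[
\Bigl|\sum_{\omega\in\Omega}e_p(\Phi(\omega))\Bigr|\le|\Omega|-p\rk T^{p-1}+p\gamma4^m.
\]
Now use $|\Omega|\le\dim\cB$, Lemma \ref{lem:jordan}, and the inequality $p^\ell(1-3\sigma/2)^m\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}]
Let $a$ be whichever of $(p\pm1)/4$ is an integer. Then $\sin(2\pi a/p)=\sqrt{1-\sigma}$, so for a sign $\eps=\pm1$ we have
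\[
\eps=\frac{e_p(a\eps)-e_p(-a\eps)}{2i\sqrt{1-\sigma}}.
\]
Multiply \eqref{eq:factor}, read as an identity between real signs, by $e_p(P(x))$ and sum over $\Omega$. Expanding each of the $2m$ signs in this way, we find that
\[
4^m\Bigl|\sum_{x\in\F}\chi(g(x))e_p(P(x))\Bigr|\le(1-\sigma)^{-m}\max_\Phi\Bigl|\sum_{\omega\in\Omega}e_p(\Phi(\omega))\Bigr|,
\]
where $\Phi$ is as in Proposition \ref{prop:equi} with $a_j,a_j'\in\{\pm a\}$. Since $1-3\sigma/2\le(1-\sigma)(1-\sigma/2)$, the bound \eqref{eq:goal} follows.
\end{proof}

\section{Cosets with a constant Wronskian}\label{sec:cosets}

\subsection{The covering}
In this section and the next, $\kappa>0$ is a sufficiently small constant depending only on $p$, and $n$ is large in terms of $q$ and $\kappa$. For bounded $n$ Theorem \ref{thm:main} is trivial. Choose $d\equiv n-1\pmod p$ with $\kappa n\le d<\kappa n+p$, and put
\[
N=\frac{n-1-d}p+1,\qquad m=n+d-1.
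\]
Constants implied by $O(d)$ depend on $p$ only, and not on $\kappa$. For $b\in A_d$ define
\[
V_b=\{b\,S(t^p):S\in G_N\}\subset G_n,\qquad W_b(f)=bf'-b'f.
\]
The linear map $W_b$ vanishes on $V_b$. It sends $A_n$ into $A_m$, because $n-d\equiv1\pmod p$.

Fix integers $m_0<m_1<\dots<m_p$ with sum $m$ and $m_p-m_0\le2p$. Since $N=n/p+O(d)$ and $m_i=n/(p+1)+O(d)$, we have
\begin{equation}\label{eq:sizes}
d<m_0,\qquad\frac n{2p(p+1)}\le N-m_i\le m_0\qquad(0\le i\le p).
\end{equation}
For $W\in A_m$, put $\nu(W)=q^m/\prod_i|\cI_{m_i}|$ if $W=\varpi_0\cdots\varpi_p$ with $\varpi_i\in\cI_{m_i}$, and $\nu(W)=0$ otherwise. Thus $\nu$ has mean $1$ on $A_m$, and $0\le\nu\le(2m)^{p+1}$. Finally let
\[
w(f)=\E_{b\in A_d}\,\nu(W_b(f))\qquad(f\in A_n).
\]

Theorem \ref{thm:main} rests on the next two propositions, in which $c_1,c_2>0$ depend only on $p$.

\begin{proposition}\label{prop:coset}
Let $P:A_n\to\Fp$ have degree at most $k$. If $b\in A_d$ and $f\in A_n$ satisfy $\nu(W_b(f))\ne0$, then
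\[
\E_{h\in V_b}\,\mu(f+h)e_p(P(f+h))\ll_pq^{-c_1n/k^2}.
\]
\end{proposition}

\begin{proposition}\label{prop:cover}
We have $\E_{f\in A_n}\,\mu^2(f)\,|w(f)-1|\ll_q q^{-c_2n}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\varpi^2\mid f$, then $\varpi\mid W_b(f)$ for every $b$, so $w(f)=0$ unless $\deg\varpi\ge m_0$. The polynomials which are not squarefree therefore contribute $O((2m)^{p+1}q^{-m_0})$ to $\E_fw(f)$. Together with Proposition \ref{prop:cover}, this gives $\E_fw(f)\ll_q1$.

Put $F(f)=\mu(f)e_p(P(f))$. Since $W_b$ is constant on the cosets of $V_b$, Proposition \ref{prop:coset} yields
\[
\E_fF(f)w(f)=\E_b\E_f\,\nu(W_b(f))\,\E_{h\in V_b}F(f+h)\ll_q q^{-c_1n/k^2}.
\]
By Proposition \ref{prop:cover}, the left-hand side is $\E_fF(f)+O_q(q^{-c_2n})$. This proves \eqref{eq:main} with $c=\min(c_1,c_2,1/2)$. For $G_n$, apply \eqref{eq:main} to $f\mapsto P(af)$ on $A_j$, for each $a\in\Fq^\times$ and $j<n$, and sum the resulting geometric series.
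\end{proof}

\subsection{Reduction to complete sums}

\begin{proof}[Proof of Proposition \ref{prop:coset}]
Write $W=W_b(f)=\varpi_0\cdots\varpi_p$, and $f_S=f+b\,S(t^p)$ for $S\in G_N$. As $d<m_0$, the polynomial $b$ is coprime to $W$, and hence to $f$. From $W\equiv bf_S'\pmod{f_S}$ we get
\[
\Res(f_S,W)=\Res(f_S,b)\Res(f_S,f_S').
\]
Here $\Res(f_S,b)=(-1)^{nd}\Res(b,f)$ is nonzero and independent of $S$. Let $\theta_i$ be a root of $\varpi_i$, and let $\chi_i$ be the quadratic character of $\Fq(\theta_i)$. Then $\Res(f_S,W)$ is $(-1)^{nm}$ times the product of the norms of the $f_S(\theta_i)$. So \eqref{eq:pellet} gives
\[
\mu(f_S)=\pm\prod_{i=0}^p\chi_i\bigl(L_i(S)+x_i\bigr),\qquad L_i(S)=S(\theta_i^p),\quad x_i=\frac{f(\theta_i)}{b(\theta_i)},
\]
with a sign independent of $S$.

The element $\theta_i^p$ has degree $m_i$ over $\Fq$. The kernel $K_i$ of $L_i$ on $G_N$ consists of the products of its minimal polynomial with the elements of $G_{N-m_i}$. By \eqref{eq:sizes}, $L_0$ is injective on $K_i$ for $i\ge1$.

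Put $u(S)=\chi_0(L_0(S)+x_0)e_p(P(f_S))$, and write $\Delta_hv(S)=v(S+h)\overline{v(S)}$. If $v_i$ is bounded by $1$ and invariant under $K_i$, then for any function $v$ on $G_N$ the Cauchy--Schwarz inequality gives
\[
|\E_Sv(S)v_i(S)|^2\le\E_S|\E_{h\in K_i}v(S+h)|^2=\E_{h\in K_i}\E_S\Delta_hv(S).
\]
The operators $\Delta_h$ preserve both the bound $1$ and invariance under each $K_i$. So we can remove the characters $\chi_1,\dots,\chi_p$ one at a time, and arrive at
\begin{equation}\label{eq:vdc}
\bigl|\E_S\,\mu(f_S)e_p(P(f_S))\bigr|^{2^p}\le\E_{h_1\in K_1,\dots,h_p\in K_p}\bigl|\E_S\Delta_{h_1}\cdots\Delta_{h_p}u(S)\bigr|.
\end{equation}
We have $\Delta_{h_1}\cdots\Delta_{h_p}u(S)=\chi_0(g_h(L_0(S)))e_p(P_h(S))$, where $P_h$ has degree at most $k$ and
\[
g_h(x)=\prod_{\omega\in\{0,1\}^p}\bigl(x+x_0+L_0(\omega_1h_1+\dots+\omega_ph_p)\bigr).
\]
The root $-x_0$ is simple unless $L_0(\sum\omega_ih_i)=0$ for some $\omega\ne0$. By the injectivity of $L_0$ on the $K_i$, this happens for a proportion at most $2^pq^{m_p-N}$ of the tuples $h$. For the other tuples, split $G_N$ into cosets of $G_{m_0}$. On each coset, $L_0$ is an affine bijection onto the field $\Fq(\theta_0)$, which has $p^{sm_0}$ elements. Theorem \ref{thm:char} with $\gamma=2^p$ now shows that the right-hand side of \eqref{eq:vdc} is $O_p(q^{-cm_0/k^2}+q^{m_p-N})$. We conclude by \eqref{eq:sizes}.
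\end{proof}

\section{Exponential sum estimates}\label{sec:exp}

We now prove Proposition \ref{prop:cover}, in which $P$ plays no part. Put
\[
z_0=\Bigl\lfloor\frac d2\Bigr\rfloor,\qquad z_1=\Bigl\lfloor\frac{2n}{3p}\Bigr\rfloor,\qquad\rho=\Bigl\lfloor\frac d{20p}\Bigr\rfloor.
\]
Since $p\ge3$, we have $z_0<z_1<m_0$ and $4z_1\le n$. Define
\[
u_b(f)=(\nu-\nu_{z_0})(W_b(f)).
\]
Let $f$ be squarefree, so that $(f,f')=1$, and let $E$ be squarefree of degree at most $z_0$. By \eqref{eq:jet}, $W_b(f)$ is equidistributed modulo $E$ as $b$ runs over $A_d$. Hence $\E_bc_E(W_b(f))=0$ unless $E=1$, and
\begin{equation}\label{eq:wminus1}
w(f)-1=\E_bu_b(f)\qquad\text{for squarefree }f.
\end{equation}

We estimate the mean square of the right-hand side by Fourier analysis. Let $\Xi$ be the $\Fq$-span of $t^{-1},\dots,t^{-n}$. The functions $e(\xi f)$ with $\xi\in\Xi$ form an orthonormal basis of the functions on $A_n$, and we write $\widehat{u_b}(\xi)=\E_{f\in A_n}u_b(f)e(-\xi f)$.

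\subsection{Major and minor frequencies}
Call $\xi\in\Xi$ \emph{major} if the bilinear form $(g,S)\mapsto(\xi g\,S(t^p))_{-1}$ on $G_d\times G_N$ has rank less than $\rho$, and \emph{minor} otherwise.

Since $u_b$ is invariant under $V_b$, we have $\widehat{u_b}(\xi)=0$ unless $(\xi b\,S(t^p))_{-1}=0$ for all $S\in G_N$. For minor $\xi$, this holds for a proportion at most $q^{-\rho}$ of the $b\in A_d$. Also $|u_b|\le q^{o(n)}$ by \eqref{eq:nuz}. The Cauchy--Schwarz inequality and Parseval's identity give
\begin{equation}\label{eq:minor}
\sum_{\xi\text{ minor}}|\E_b\widehat{u_b}(\xi)|^2\le q^{-\rho}\,\E_b\sum_{\xi}|\widehat{u_b}(\xi)|^2\le q^{-\rho+o(n)}.
\end{equation}

\begin{lemma}\label{lem:major}
Every major $\xi$ can be written as $a_0/a+\theta$, where $a\in\cO$ is monic, $a_0\in\Fq[t]$, $\deg a_0<\deg a<p\rho$ and $|\theta|<q^{2p\rho-n}$. There are at most $q^{d/5}$ major frequencies.
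\end{lemma}

\begin{proof}
Among the $S\in\cO$ of degree less than $pN$, those with $\|S\xi\|<q^{-d}$ form a subspace of codimension less than $\rho$. For each $0\le j\le N-\rho$, this subspace contains a monic $S_j$ in the span of $t^{pj},t^{p(j+1)},\dots,t^{p(j+\rho-1)}$. Put $a=S_0$, and write $a\xi=a_0+\beta$ with $a_0\in\Fq[t]$ and $|\beta|<q^{-d}$. It is enough to show that $|\beta|<q^{2p\rho-n}$.

Suppose that $|\beta|=q^{-v}\ne0$, and let $j=\lceil(v-d)/p\rceil+\rho$. If $j\le N-\rho$, then
\[
q^{p\rho-d}\le|S_j\beta|<q^{2p\rho-d}<1,
\]
whereas $\|S_j\beta\|=\|aS_j\xi\|\le|a|\,\|S_j\xi\|<q^{p\rho-d}$. This is impossible. So $j-1\ge N-\rho$, which gives $v>pN+d-2p\rho>n-2p\rho$.

There are at most $q^\rho$ choices for $a$, at most $q^{p\rho}$ for $a_0$, and then at most $q^{2p\rho}$ for $\xi$. The product is at most $q^{4p\rho}\le q^{d/5}$.
\end{proof}

\subsection{Periodic functions}
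The Riemann hypothesis enters through the following lemma.

\begin{lemma}\label{lem:periodic}
Suppose that $l+\deg Q+z_1\le m$, and that the product of the distinct prime factors of $Q$ has degree at most $z_1$. If $F$ is $R_{l,Q}$-periodic on $A_m$, then
\[
\bigl|\E_{W\in A_m}(\nu-\nu_{z_1})(W)F(W)\bigr|\le q^{-m/2+o(n)}\|F\|_{l,Q}.
\]
\end{lemma}

\begin{proof}
Let $F_0$ be the mean of $F$ on $G_{l,Q}$. Since $z_1<m_0$, every element of the support of $\nu$ is coprime to $Q$. For a character $\lambda$ of $G_{l,Q}$ we have
\[
\E_W\nu(W)\lambda(W)=\prod_{i=0}^p\E_{\varpi\in\cI_{m_i}}\lambda(\varpi).
\]
Expanding $F$ in characters and using \eqref{eq:RH}, we see that $\E\,\nu F$ differs from $F_0$ by at most $q^{-m/2+o(n)}\|F\|_{l,Q}$.

The function $F$ is invariant under translation by $QG_{z_1}$. If $\deg E\le z_1$ and $E\nmid Q$, then $c_E$ has mean zero on each coset of $QG_{z_1}$, so $\E\,c_EF=0$. All squarefree divisors of $Q$ have degree at most $z_1$. Thus \eqref{eq:raman} gives $\E\,\nu_{z_1}F=F_0$.
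\end{proof}

To apply this lemma we must describe the image of $W_b$. The ring $\Fq[t]$ is free over $\cO$ with basis $1,t,\dots,t^{p-1}$. Define $\cO$-linear maps $\cC:\Fq[t]\to\cO$ and $I:\Fq[t]\to\Fq[t]$ by
\[
\cC(t^i)=0,\quad I(t^i)=\frac{t^{i+1}}{i+1}\quad(0\le i<p-1),\qquad\cC(t^{p-1})=1,\quad I(t^{p-1})=0.
\]
Then $\deg\cC(g)\le\deg g$ and $\deg I(g)\le\deg g+1$. A polynomial $g$ is a derivative if and only if $\cC(g)=0$, and in that case $g=I(g)'$. Since $(b^{p-1}f)'=b^{p-2}W_b(f)$, we have
\begin{equation}\label{eq:image}
W_b(f)=W\iff\cC(b^{p-2}W)=0\ \text{ and }\ b^{p-1}f-I(b^{p-2}W)\in\cO.
\end{equation}
We detect the first condition by a divisor-switching identity, as in the $\delta$-method of Duke, Friedlander and Iwaniec \cite{DFI}. The resulting functions are invariant under multiplication by $p$th powers, and this extra saving is what allows us to include $p=3$.

\begin{lemma}\label{lem:delta}
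For $b\in A_d$, the indicator function of $\{W\in A_m:\cC(b^{p-2}W)=0\}$ is a linear combination, with coefficients of total modulus at most $2$, of functions $\Phi$ of the following kind: $\Phi$ is $R_{l,M}$-periodic for some $l$ and some $M\in\cO$, and
\[
l+\deg M\le n/2+O(d),\qquad\|\Phi\|_{l,M}\le q^{n/4-n/(2p)+O(d)}.
\]
\end{lemma}

\begin{proof}
Let $H$ be the least integer with $2pH>m+(p-2)d$, so that $H=n/(2p)+O(d)$. Put $Y(W)=\cC(b^{p-2}W)$, an element of $\cO$ of degree less than $2pH$. For every such element $Y$,
\[
q^H1_{Y=0}=\sum_{\deg M=pH}1_{M\mid Y}-\sum_{\deg M<pH}1_{M\mid Y}\,1_{\deg Y=\deg M+pH},
\]
where $M$ runs over the monic elements of $\cO$. Indeed, this is clear for $Y=0$, and for $Y\ne0$ the two sums count complementary divisors. Write the condition on $\deg Y$ as the difference of two inequalities. We obtain a combination, with coefficients of total modulus at most $1+2/(q-1)\le2$, of the functions
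\[
\Phi(W)=1_{M\mid Y(W)}\,1_{\deg Y(W)<pJ},
\]
where $J\le2H$ and $J-H-(\deg M)/p\in\{0,1\}$. Put $l=p(2H-J)$, so that $l+\deg M\le pH$.

Let $S\in\cO$ be monic and coprime to $M$, and let $W,W_1\in A_m$ satisfy $W_1\equiv SW\pmod{R_{l,M}}$. By $\cO$-linearity, $Y(W_1)\equiv SY(W)\pmod M$. Moreover $SW-t^{\deg S}W_1$ has degree less than $\deg S+m-l$, and $t^{\deg S}\in\cO$. Hence
\[
\deg\bigl(SY(W)-t^{\deg S}Y(W_1)\bigr)<\deg S+pJ.
\]
It follows that $\Phi(W_1)=\Phi(W)$. Taking $S=1$, we see that $\Phi$ is $R_{l,M}$-periodic. In general, we see that it is invariant under the subgroup $\Gamma\subset G_{l,M}$ formed by the classes of such $S$. The prime factors of $M$ in $\cO$ are the $p$th powers of its prime factors in $\Fq[t]$, so
\[
|\Gamma|=q^{l/p}\,|(\cO/M\cO)^\times|=q^{l/p}|M|^{1/p-1}\phi(M).
\]
Thus the number of characters occurring in the expansion of $\Phi$ is at most
\[
[G_{l,M}:\Gamma]=(q^l|M|)^{1-1/p}\le q^{(p-1)H}.
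\]

On the support of $\Phi$, there are at most $q^{H+1}$ possible values of $Y(W)$. Each has $q^{2pH-2H}$ preimages under $\cC$ in $G_{2pH}$, and $W\mapsto b^{p-2}W$ is injective. So $\E_{W\in A_m}\Phi(W)\le q^{-H+O(d)}$. The mean square of $\Phi$ on $G_{l,M}$ is larger by a factor of at most $|M|/\phi(M)\le q^d$. By the Cauchy--Schwarz inequality and Parseval's identity,
\[
\|\Phi\|_{l,M}\le q^{(p-1)H/2}q^{-H/2+O(d)}=q^{n/4-n/(2p)+O(d)}.\qedhere
\]
\end{proof}

\subsection{The major frequencies}
We write $\nu-\nu_{z_0}=(\nu-\nu_{z_1})+(\nu_{z_1}-\nu_{z_0})$ and treat the two parts in turn.

\begin{lemma}\label{lem:part1}
For every major $\xi$ and every $b\in A_d$,
\[
\bigl|\E_{f\in A_n}(\nu-\nu_{z_1})(W_b(f))\,e(-\xi f)\bigr|\le q^{-n/12+O(d)}.
\]
\end{lemma}

\begin{proof}
For $W\in A_m$, let $\mathcal S(W)$ be the set of $f\in A_n$ with $b^{p-1}f-I(b^{p-2}W)\in\cO$, and put $\Psi(W)=\sum_{f\in\mathcal S(W)}e(-\xi f)$. By \eqref{eq:image}, the average to be estimated equals
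\begin{equation}\label{eq:switch}
q^{m-n}\,\E_{W\in A_m}(\nu-\nu_{z_1})(W)\,\Psi(W)\,1_{\cC(b^{p-2}W)=0}.
\end{equation}
The element of $\cO$ in the definition of $\mathcal S(W)$ has degree at most $n+O(d)$ and determines $f$. Therefore $|\Psi|\le q^{n/p+O(d)}$.

Write $\xi=a_0/a+\theta$ as in Lemma \ref{lem:major}, and put $l_0=2p\rho$ and $Q_0=ab^p\in\cO$. We claim that $\Psi$ is $R_{l_0,Q_0}$-periodic. If $W_1,W_2\in A_m$ are congruent, then $I(b^{p-2}(W_1-W_2))$ is a multiple of $Q_0$ of degree at most $(p-2)d+m-l_0$. So it equals $b^{p-1}h$, where $a\mid h$ and $\deg h\le n-1-l_0$. Then $\mathcal S(W_1)=\mathcal S(W_2)+h$. Also $e(\xi h)=1$, because $a\mid h$ and $|\theta h|<q^{-1}$. This proves the claim. Since $l_0+\deg Q_0=O(d)$, it follows that $\|\Psi\|_{l_0,Q_0}\le q^{n/p+O(d)}$.

Now insert Lemma \ref{lem:delta} in \eqref{eq:switch}. Each product $\Phi\Psi$ is periodic with parameters $\max(l,l_0)$ and $MQ_0$. We have $\max(l,l_0)+\deg MQ_0\le n/2+O(d)$. As $M$ is a $p$th power, the distinct prime factors of $MQ_0$ have total degree at most $n/(2p)+O(d)\le z_1$. So Lemma \ref{lem:periodic} applies. By \eqref{eq:submult}, the modulus of \eqref{eq:switch} is at most
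\[
q^{-n/2}\,q^{n/4-n/(2p)}\,q^{n/p}\,q^{O(d)}=q^{-n/4+n/(2p)+O(d)}\le q^{-n/12+O(d)}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:part2}
For every $\xi\in\Xi$,
\[
\E_{b\in A_d}\bigl|\E_{f\in A_n}(\nu_{z_1}-\nu_{z_0})(W_b(f))\,e(-\xi f)\bigr|\le q^{-d/2+o(n)}.
\]
\end{lemma}

\begin{proof}
The function $\nu_{z_1}-\nu_{z_0}$ is a linear combination of the characters $e(\alpha W)$, where $\alpha$ runs over distinct fractions modulo $\Fq[t]$ whose denominators are squarefree of degree at most $z_1$. Each coefficient has modulus at most $q^{-z_0+o(n)}$. A fraction $\alpha$ contributes to the inner average only if $e(\alpha W_b(f))=e(\xi f)$ for all $f\in G_n$.

Let $\beta$ be the difference of two such fractions. Its denominator $E$ is squarefree of degree at most $2z_1\le n/2$, and $e(\beta(bf'-b'f))=1$ for all $f\in G_n$. By \eqref{eq:jet}, the pair $(f,f')$ takes all values modulo $E$. Hence $E$ divides $b$ and $b'$, that is, $E^2\mid b$. So at most $\sum_{E^2\mid b}|E|$ fractions contribute. The mean of this quantity over $b\in A_d$ is $\sum_{\deg E\le d/2}|E|^{-1}\le d$.
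\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cover}]
For $\kappa$ small and $n$ large, Lemmas \ref{lem:part1} and \ref{lem:part2} give $|\E_b\widehat{u_b}(\xi)|\le q^{-d/4}$ for every major $\xi$. With \eqref{eq:minor} and Lemma \ref{lem:major}, we obtain
\[
\E_{f\in A_n}|\E_bu_b(f)|^2=\sum_{\xi\in\Xi}|\E_b\widehat{u_b}(\xi)|^2\le q^{-\rho+o(n)}+q^{d/5-d/2}\le q^{-\rho/2}.
\]
The proposition follows from \eqref{eq:wminus1} and the Cauchy--Schwarz inequality, with $c_2=\kappa/(80p)$.
\end{proof}

The proof of Theorem \ref{thm:main} is now complete.

\section{Consequences and a lower bound}\label{sec:conseq}

\begin{proof}[Proof of Corollary \ref{cor:weyl}]
The maps $f\mapsto f^{p^i}$ are $\Fp$-linear. Writing the exponents of $F$ in base $p$, we see that $f\mapsto\Tr_{\Fq/\Fp}(F(f))_{-1}$ has degree at most $(p-1)(1+\log_pj)$. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:circuits}]
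By the approximation theorem of Razborov \cite{Raz} and Smolensky \cite{Smo}, there is a random polynomial over $\Fp$ in the input bits, of degree $O_{p,h}((\log S)^h)$, which equals the output of the circuit at any given input with probability at least $3/4$. Each input bit has degree at most $(p-1)s$ as a function of $f$.

Take $j$ independent copies of this polynomial. Let $P$ be $1$ if more than half of them equal $1$, and $0$ otherwise. Every function $\Fp^j\to\Fp$ has degree at most $(p-1)j$, so $P$ has degree $O_{q,h}(j(\log S)^h)$. By Hoeffding's inequality, some choice of $P$ differs from $F$ on a proportion at most $\exp(-j/8)$ of $A_n$. Since $1_{P=1}=\E_{a\in\Fp}e_p(a(P-1))$, Theorem \ref{thm:main} gives
\[
\E_{f\in A_n}\mu(f)F(f)\ll_q\exp(-j/8)+\exp\bigl(-c'nj^{-2}(\log S)^{-2h}\bigr)
\]
with $c'=c'(q,h)>0$. We take $j=\lfloor n^{1/3}(\log S)^{-2h/3}\rfloor$; if this is $0$, the claim is trivial.
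\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:primes}]
We have $\Lambda(f)=-\sum_{E\mid f}\mu(E)\deg E$, so the sum in question is
\[
-\sum_{z<j\le n}j\sum_{g\in A_{n-j}}\sum_{E\in A_j}\mu(E)e_p(P(gE)).
\]
For fixed $g$, the function $E\mapsto P(gE)$ has degree at most $k$. Apply Theorem \ref{thm:main} to the innermost sum.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
For $\varpi\in\cI_j$, the condition $\varpi\mid f$ consists of $sj$ affine equations over $\Fp$. Its indicator function therefore has degree at most $(p-1)sj$. Let $P(f)=\sum_{\varpi\in\cI_j}a_\varpi1_{\varpi\mid f}$, where the $a_\varpi$ are independent and uniform in $\Fp$. The expectation of $e_p(P(f))$ is $1$ if $f$ has no prime factor of degree $j$, and $0$ otherwise. So the expectation of $\sum_{f\in A_n}\mu(f)e_p(P(f))$ is the coefficient of $x^n$ in $(1-qx)(1-x^j)^{-|\cI_j|}$. As $j\ge2$ divides $n$, this coefficient is
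\[
\binom{|\cI_j|+n/j-1}{n/j}\ge\Bigl(\frac{j|\cI_j|}n\Bigr)^{n/j}\ge q^n(2n)^{-n/j}.
\]
Some choice of the $a_\varpi$ gives a sum of at least this modulus.
\end{proof}

\end{document}
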